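# Commutants and unitary equivalence of analytic multiplication operators with arbitrary symbols

Claude

*Autonomous unpublished manuscript*

**Abstract.** For arbitrary nonconstant $f,g\in H^\infty$ we determine which points of a fibre can be linked by an operator intertwining the Toeplitz operators $T_f$ and $T_g$. This characterizes the existence of intertwiners and gives the double commutant of every $T_f$. We classify all analytic Toeplitz operators up to unitary equivalence and find their reducing subspaces: $\{T_f,T_f^*\}'$ is always the von Neumann algebra of a free group tensored with a type I factor. We also prove the Cowen–Thomson commutant theorem for every nonconstant symbol in the disc algebra, and for every nonconstant multiplier of an analytic Hölder algebra.

## 1. Introduction

Duru, İlter and Kitover [DIK] show that, on a Hölder algebra, an operator commuting with a real multiplier with finite fibres acts fibre by fibre. They determine the commutant when the multiplier has finitely many full bi-Lipschitz branches. We treat holomorphic multipliers, the classical setting of the commutant problem, with no assumption on fibres or branches. For a suitable notion of fullness, it turns out that commuting operators live exactly on the full branches.

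Let $\mathbb D$ be the unit disc, $\mathbb T$ the circle, and $T_f$ multiplication by $f\in H^\infty$ on $H^2$. Inner functions are nonconstant by convention. For inner $u$, put $K_u=H^2\ominus uH^2$ and $\deg u=\dim K_u\le\infty$.

### Previous results

*Commutants.* After Deddens–Wong [DW] and Baker–Deddens–Ullman [BDU], Thomson [T] and Cowen [C1] proved that $\{T_f\}'=\{T_B\}'$ for a finite Blaschke product $B$, provided that

> (CT) for some $c\in\mathbb D$, the inner factor of $f-f(c)$ is a finite Blaschke product.

See [GH2] for the Bergman space. The conclusion fails for general $f\in H^\infty$ [A, C2]. Whether (CT) covers the disc algebra is raised in [GL, §6].

*Intertwiners.* Deddens [D] asked when $XT_f=T_gX$ has a nonzero solution, and settled the cases of univalent and inner $f$. Bourdon and Shapiro [BS] treated covering maps, and symbols that singly cover an open set meeting $g(\mathbb D)$.

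*Reducing subspaces.* Nordgren [N] asked whether $T_f$ can be reducible only when $f$ is a function of an inner function of degree greater than one. Abrahamse [A] showed that the covering map of an annulus is a counterexample; see also [AB]. For covering maps on the Bergman space, Guo and Huang [GH1] obtained free group von Neumann algebras.

*Unitary equivalence.* Cowen [C3] showed that $T_{h\circ u}\cong T_{h\circ v}$ when $u,v$ are inner of the same degree. He proved the converse under a finiteness hypothesis of type (CT).

### New results

For nonconstant $f,g\in H^\infty$ define
$$\mathcal I(g,f)=\{X\in\mathcal B(H^2):T_gX=XT_f\},$$
$$\Gamma(g,f)=\{(\alpha(t),\varphi(t)):\ t\in\mathbb D,\ \alpha\text{ inner},\ \varphi:\mathbb D\to\mathbb D\text{ holomorphic},\ g\circ\alpha=f\circ\varphi\}.$$
Write $\Gamma_f=\Gamma(f,f)$.

**Theorem A.** *Let $f,g\in H^\infty$ be nonconstant.*

1. *$(z,w)\in\Gamma(g,f)$ if and only if some $X\in\mathcal I(g,f)$ satisfies $(Xk)(z)=k(w)$ for all $k\in H^2$.*
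2. *A bounded operator $X$ belongs to $\mathcal I(g,f)$ if and only if, for almost every $z\in\mathbb D$, we have $(Xk)(z)=0$ whenever $k$ vanishes on $\{w:(z,w)\in\Gamma(g,f)\}$.*
3. *$\mathcal I(g,f)\ne\{0\}$ if and only if $g\circ\alpha=f\circ\varphi$ for some inner $\alpha$ and some holomorphic self-map $\varphi$ of $\mathbb D$.*
4. *$\{T_f\}''=\{T_k:\ k\in H^\infty,\ k(z)=k(w)\text{ for all }(z,w)\in\Gamma_f\}$. In particular, $\{T_f\}'=\{T_z\}'$ if and only if $\Gamma_f$ is the diagonal.*

Formula (3) below expresses each intertwiner as a sum over these fibres.

Call a nonconstant $h\in H^\infty$ *primitive* if $h=k\circ v$, with $k\in H^\infty$ and $v$ inner, forces $v\in\operatorname{Aut}\mathbb D$. Put $G_h=\{\gamma\in\operatorname{Aut}\mathbb D:h\circ\gamma=h\}$. For $\gamma\in\operatorname{Aut}\mathbb D$, the formula
$$U_\gamma k=j_\gamma\cdot(k\circ\gamma^{-1}),\qquad j_\gamma^2=(\gamma^{-1})',$$
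defines a unitary on $H^2$, up to sign. Let $L(G)$ denote the von Neumann algebra of a group $G$.

**Theorem B.** *Every nonconstant $f\in H^\infty$ factors as $f=h\circ u$ with $h$ primitive and $u$ inner, uniquely up to $(h,u)\mapsto(h\circ\gamma^{-1},\gamma\circ u)$. The group $G_h$ is free, possibly trivial. Moreover:*

1. *Under the Wold decomposition $H^2\cong H^2\otimes K_u$,*
$$\{T_f,T_f^*\}'=\{U_\gamma:\gamma\in G_h\}''\,\bar\otimes\,\mathcal B(K_u)\ \cong\ L(G_h)\,\bar\otimes\,\mathcal B(K_u).$$
2. *$T_f$ is reducible if and only if $f$ is a function of an inner function of degree greater than one, or $f\circ\gamma=f$ for some automorphism $\gamma\neq\mathrm{id}$.*
3. *For $g\in H^\infty$, $T_g$ is unitarily equivalent to $T_f$ if and only if $g=h\circ v$ with $v$ inner and $\deg v=\deg u$.*

Let $Q_f=P[|f|^2]-|f|^2$ be the Garsia function, where $P$ is the Poisson integral. Consider the condition
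$$\limsup_{|z|\to1}Q_f(z)<\sup_{\mathbb D}Q_f.\tag{$*$}$$
The left side is zero for $f$ in the disc algebra $A(\mathbb D)$, and more generally for $f\in H^\infty\cap VMOA$. So all nonconstant functions in these classes satisfy $(*)$.

**Theorem C.** *Condition $(*)$ defines a dense open subset of $H^\infty$. If $f$ satisfies it, then $f=h\circ B$ and $\{T_f\}'=\{T_B\}'$ for a finite Blaschke product $B$. Moreover, every analytic Toeplitz operator quasisimilar to $T_f$ is unitarily equivalent to $T_f$.*

For continuous symbols, the conclusion about commutants does not depend on the space. Write $\Delta_wa(\zeta)=(a(\zeta)-a(w))/(\zeta-w)$. Call a Banach algebra $\mathcal A\subset A(\mathbb D)$ *admissible* if it contains the polynomials, is stable under $\Delta_w$ for $w\in\mathbb D$, and contains $1/a$ whenever $a\in\mathcal A$ has no zeros on $\overline{\mathbb D}$. Examples are $A(\mathbb D)$ and the analytic Hölder algebras $\Lambda_\beta=A(\mathbb D)\cap C^\beta(\overline{\mathbb D})$, $0<\beta<1$.

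**Theorem D.** *Let $\mathcal A$ be admissible, let $f\in\mathcal A$ be nonconstant, and let $B$ be as in Theorem C. Let $\mathcal E$ be a Banach space of holomorphic functions on $\mathbb D$, with continuous point evaluations and $\mathcal A\mathcal E\subset\mathcal E$. Then the multiplication operators $M_f$ and $M_B$ on $\mathcal E$ have the same commutant.*

*For $\mathcal E=\mathcal A=\Lambda_\beta$ this commutant is isomorphic to $M_n(\Lambda_\beta)$, where $n=\deg B$. The operator with matrix $A$ has spectrum $\bigcup_{|\lambda|\le1}\sigma(A(\lambda))$.*

This covers all disc algebra symbols on the Hardy spaces $H^p$ and Bergman spaces $A^p$, $p\ge1$. On $\Lambda_\beta$ it gives a finite matrix description, of the kind obtained in [DIK], for every nonconstant multiplier. Section 8 gives a Hölder symbol that violates (CT).

To my knowledge, the operator-theoretic statements of Theorems A–D are new outside the special cases described above. The factorization in Theorem B is close to work of Ball [Ba] and Stephenson [S], and I claim no novelty for it. The use of local inverses and of eigenvectors of $T_f^*$ goes back to [DW, BDU, T, C1]. The main new steps are the boundary uniqueness argument of Proposition 4 and the averaging argument of Proposition 8.

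## 2. Branches

Let $m$ be normalized Lebesgue measure on $\mathbb T$. We use four classical facts.

**(F1)** (Littlewood, Löwner, Ryff [Ry].) Let $\varphi$ be a holomorphic self-map of $\mathbb D$. Then $k\mapsto k\circ\varphi$ is bounded on $H^2$. The set $\{\zeta\in\mathbb T:\varphi(\zeta)\in N\}$ is null for each null set $N\subset\mathbb T$. The boundary function of $k\circ\varphi$ is $k(\varphi(\zeta))$ almost everywhere. An inner $\varphi$ carries $m$ to harmonic measure at $\varphi(0)$.

**(F2)** (Frostman, Rudin [Ru].) Call $\lambda$ *regular* for a nonconstant $f\in H^\infty$ if the inner factor of $f-\lambda$ is a constant or a Blaschke product with simple zeros. Almost every $\lambda\in\mathbb C$ is regular. In particular, inner functions have dense range in $\mathbb D$, and injective inner functions are automorphisms.

**(F3)** (Luzin–Privalov.) A holomorphic function on $\mathbb D$ with nontangential limit $0$ on a set of positive measure is identically zero.

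**(F4)** (Wold.) For inner $u$, the map $k\otimes e\mapsto(k\circ u)e$ is a unitary $H^2\otimes K_u\to H^2$. It carries $T_h\otimes I$ to $T_{h\circ u}$.

Fix nonconstant $f,g\in H^\infty$ and consider the analytic curve
$$V=V(g,f)=\{(z,w)\in\mathbb D^2:g(z)=f(w)\}.$$
Its irreducible components are called *branches*. They form a locally finite family of closed subsets of $\mathbb D^2$, and neither coordinate is constant on a branch. The normalization of a branch $S$ carries a nonconstant bounded holomorphic function, so its universal cover is $\mathbb D$. This gives a holomorphic surjection
$$(\alpha_S,\varphi_S):\mathbb D\to S.$$
Call $S$ *full* if $\alpha_S$ is inner, and *two-sided* if both $\alpha_S$ and $\varphi_S$ are inner.

**Lemma 1.** (a) *For every branch, $\max(|\alpha_S|,|\varphi_S|)=1$ almost everywhere on $\mathbb T$.*

(b) *If $g\circ\alpha=f\circ\varphi$ with $\alpha$ inner, then $(\alpha,\varphi)$ maps into a full branch. This branch is two-sided if $\varphi$ is inner. Hence $\Gamma(g,f)$ is the union of the full branches.*

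*Proof.* (a) Otherwise the image of some radius converges to a point of $S$. The normalization map is proper with finite fibres, so the image of this radius in the normalization also converges. Its tail lies in an evenly covered neighbourhood, so the radius itself converges in $\mathbb D$. This is absurd.

(b) The nonconstant map $(\alpha,\varphi)$ has its image in one branch $S$. It lifts to the normalization and then to the universal cover, so $(\alpha,\varphi)=(\alpha_S,\varphi_S)\circ\omega$ for a self-map $\omega$ of $\mathbb D$. Since $\alpha$ is inner, so is $\omega$. By (F1), $\alpha_S$ is inner, and $\varphi_S$ is inner if $\varphi$ is. ∎

The function $Q_f$ is continuous and strictly positive on $\mathbb D$. By Fatou's theorem it has radial limit $0$ almost everywhere.

**Lemma 2.** *For every holomorphic self-map $\varphi$ we have $Q_{f\circ\varphi}\le Q_f\circ\varphi$. Equality holds everywhere if $\varphi$ is inner, and nowhere otherwise. Consequently $Q_g(z)\le Q_f(w)$ on each full branch, with equality everywhere if the branch is two-sided and nowhere otherwise.*

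*Proof.* The difference $Q_f\circ\varphi-Q_{f\circ\varphi}=P[|f|^2]\circ\varphi-P[|f\circ\varphi|^2]$ is bounded and harmonic. Since $P[|f|^2]$ is the real part of an $H^2$ function, (F1) applies to it. So the boundary value of the difference is $Q_f(\varphi(\zeta))>0$ where $|\varphi(\zeta)|<1$, and is $0$ almost everywhere else. For the last assertion, use $Q_g\circ\alpha_S=Q_{g\circ\alpha_S}=Q_{f\circ\varphi_S}$. ∎

## 3. Proof of Theorem A

Let $P_+$ be the orthogonal projection of $L^2(\mathbb T)$ onto $H^2$, and let $H^2_-=L^2\ominus H^2$. We use the bilinear form
$$[a,b]=\int_{\mathbb T}a(\zeta)b(\zeta)\,\zeta\,dm(\zeta).$$
Each of $H^2$ and $H^2_-$ is its own annihilator. For $w\in\mathbb D$, the function $c_w=(\zeta-w)^{-1}$ lies in $H^2_-$, and
$$[a,c_w]=(P_+a)(w),\qquad \Delta_wf=P_+(fc_w).$$

For $X\in\mathcal I(g,f)$ define a holomorphic function on $\mathbb D^2$ by
$$R_X(z,w)=(X\Delta_wf)(z).$$
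Let $\operatorname{supp}X$ be the union of the branches on which $R_X\not\equiv0$. The intertwining relation says that
$$X\big((f-g(z))k\big)(z)=0\qquad(k\in H^2,\ z\in\mathbb D).\tag{1}$$
For $b\in H^\infty$ we have $(b-b(w))\Delta_wf=(f-f(w))\Delta_wb$. Therefore
$$R_{XT_b}(z,w)=b(w)R_X(z,w),\qquad R_{T_bX}(z,w)=b(z)R_X(z,w)\qquad\text{on }V.\tag{2}$$

**Lemma 3.** *Suppose $g(z)$ is regular for $f$, and list the fibre $f^{-1}(g(z))$ as $w_1,w_2,\dots$. Let $B_N$ be the Blaschke product with zeros $w_j$, $j>N$, with the usual normalization. Then*
$$(Xk)(z)=\lim_{N\to\infty}\sum_{j\le N}\frac{R_X(z,w_j)}{f'(w_j)}\,B_N(w_j)\,k(w_j)\qquad(k\in H^2).\tag{3}$$
*In particular, $(Xk)(z)=0$ if $k$ vanishes on $\{w:(z,w)\in\operatorname{supp}X\}$. An intertwiner with empty support is zero.*

*Proof.* By (1), regularity and Beurling's theorem, the functional $k\mapsto(Xk)(z)$ annihilates every function that vanishes on the fibre. The function $e_j=\Delta_{w_j}f/f'(w_j)$ satisfies $e_j(w_i)=\delta_{ij}$. So the functional annihilates $B_Nk-\sum_{j\le N}B_N(w_j)k(w_j)e_j$. Since $B_Nk\to k$ in $H^2$, formula (3) follows. The argument includes finite and empty fibres. Finally, $g(z)$ is regular for $f$ for almost every $z$. ∎

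**Proposition 4.** *Every branch contained in $\operatorname{supp}X$ is full.*

*Proof.* Put $\kappa_n=\overline{\zeta\,X^*\zeta^n}\in H^2_-$ and $\kappa(z)=\sum_{n\ge0}z^n\kappa_n$. Then $\|\kappa_n\|\le\|X\|$ and $(Xk)(z)=[k,\kappa(z)]$. Hence
$$R_X(z,w)=[fc_w,\kappa(z)]=\sum_n z^nr_n(w),\qquad r_n=P_+(f\kappa_n),$$
and $(r_n)$ is bounded in $H^2$.

By (1), the function $(f-g(z))\kappa(z)$ annihilates $H^2$, so it belongs to $H^2$. It therefore equals its own projection $P_+(f\kappa(z))$. This gives
$$\sum_nz^nr_n(\eta)=\big(f(\eta)-g(z)\big)\sum_nz^n\kappa_n(\eta).\tag{4}$$
There is a single null set $N\subset\mathbb T$ such that (4) holds, with absolutely convergent series, for all $\eta\in\mathbb T\setminus N$ and all $z\in\mathbb D$. Indeed, (4) amounts to countably many identities between Taylor coefficients in $z$, and $\sum\rho^n(|r_n|+|\kappa_n|)<\infty$ almost everywhere for each rational $\rho\in(0,1)$.

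Let $S$ be a branch that is not full, and write $(\alpha,\varphi)=(\alpha_S,\varphi_S)$. The set $E=\{\zeta\in\mathbb T:|\alpha(\zeta)|<1\}$ has positive measure. By Lemma 1(a) and (F1), almost every $\zeta\in E$ satisfies
$$\varphi(\zeta)\in\mathbb T\setminus N,\qquad f(\varphi(\zeta))=g(\alpha(\zeta)).$$

Consider the holomorphic function
$$F=R_X(\alpha,\varphi)=\sum_n\alpha^n\cdot(r_n\circ\varphi).$$
The sequence $(r_n\circ\varphi)$ is bounded in $H^2$, so its nontangential maximal functions $M_n$ are bounded in $L^2$. Thus, almost everywhere, $\sum\rho^nM_n<\infty$ for all $\rho\in(0,1)$. By dominated convergence and (F1), at almost every $\zeta\in E$ the function $F$ has nontangential limit
$$\sum_n\alpha(\zeta)^nr_n(\varphi(\zeta)).$$
This is zero by (4). By (F3), $F\equiv0$, so $R_X$ vanishes on $S$. ∎

*Proof of Theorem A.* (1) Let $(z_0,w_0)\in\Gamma(g,f)$. After precomposing with an automorphism, we have $g\circ\alpha=f\circ\varphi$ with $\alpha$ inner, $\alpha(0)=z_0$ and $\varphi(0)=w_0$. Put $e=1-\bar z_0\alpha\in K_\alpha$ and
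$$(Xk)(z)=\sum_{n\ge0}\langle k\circ\varphi,\alpha^ne\rangle z^n=\int_{\mathbb T}(k\circ\varphi)\,\frac{\alpha-z_0}{\alpha-z}\,dm.$$
This is composition with $\varphi$, followed by the map $I\otimes\langle\cdot,e\rangle$ in the decomposition (F4) for $\alpha$. The first map intertwines $T_f$ with $T_{f\circ\varphi}=T_{g\circ\alpha}$. The second intertwines $T_{g\circ\alpha}$ with $T_g$. So $X\in\mathcal I(g,f)$, and $(Xk)(z_0)=k(w_0)$.

Conversely, suppose $X\in\mathcal I(g,f)$ and $(Xk)(z_0)=k(w_0)$ for all $k$. By (1), $f(w_0)=g(z_0)$. Let $d$ be the order of the zero of $f-f(w_0)$ at $w_0$. Then
$$R_X(z_0,w)=\frac{f(w)-f(w_0)}{w-w_0}$$
vanishes at $w_0$ to order exactly $d-1$. If no full branch passed through $(z_0,w_0)$, then $R_X$ would vanish on $V$ near this point. For $z\ne z_0$ tending to $z_0$, the function $R_X(z,\cdot)$ would have $d$ distinct zeros tending to $w_0$. This contradicts Hurwitz's theorem.

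(2) Necessity follows from Lemma 3, Proposition 4 and Lemma 1(b). For sufficiency, apply the condition to $(f-g(z))k$. This gives (1) for almost every $z$, and so for all $z$.

(3) This follows from parts 1 and 2.

(4) Each element of $\{T_f\}''$ commutes with $T_z$, so it equals $T_k$ for some $k\in H^\infty$. For $(z,w)\in\Gamma_f$ and $X$ as in part 1,
$$k(w)=(Xk)(z)=k(z)(X1)(z)=k(z).$$
Conversely, suppose $k(z)=k(w)$ on $\Gamma_f$. Apply part 2 to $(k-k(z))l$ for $l\in H^2$. This shows that every $X\in\{T_f\}'$ commutes with $T_k$. ∎

Composing the operators of part 1 shows that $\Gamma$ is transitive:
$$(x,y)\in\Gamma(f_1,f_2),\quad(y,x')\in\Gamma(f_2,f_3)\quad\Longrightarrow\quad(x,x')\in\Gamma(f_1,f_3).\tag{5}$$

## 4. Primitive symbols

The next lemma uses conditional expectations in the manner of [Ba].

**Lemma 5.** *Every nonconstant $f\in H^\infty$ equals $h\circ u$ with $h$ primitive and $u$ inner.*

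*Proof.* Let $\mathcal V$ be the set of inner $v$ with $v(0)=0$ and $f\in H^\infty\circ v$. It contains the identity. Let $\Sigma$ be the intersection of the completed $\sigma$-algebras on $\mathbb T$ generated by the functions $v\in\mathcal V$.

Each space $L^2\circ v=\overline{\operatorname{span}}\{v^n:n\in\mathbb Z\}$ reduces $P_+$. So does their intersection $L^2(\Sigma)$. Hence the conditional expectation $\mathbb E$ onto $\Sigma$ commutes with $P_+$. Put
$$\mathcal H=H^2\cap L^2(\Sigma)=\bigcap_{v\in\mathcal V}H^2\circ v.$$
For $n\geq1$, the function $\mathbb E\zeta^n$ is a bounded element of $\mathcal H$ that vanishes at $0$.

The space $\mathcal H_0=\{k\in\mathcal H:k(0)=0\}$ contains $f-f(0)$. Let $d$ be the least order of vanishing at $0$ of its nonzero elements. Choose a unit vector $u\in\mathcal H_0$ orthogonal to the elements of order greater than $d$. For $k\in\mathcal H_0$ and $n\ge1$,
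$$\int\bar uk\,\zeta^n\,dm=\langle k\,\mathbb E\zeta^n,u\rangle=0.$$
Taking $k=u$ shows that $u$ is inner. The general case shows that $k/u\in\mathcal H$. Thus $\mathcal H=\mathbb C\oplus u\mathcal H$. Iterating, and using $\bigcap_nu^nH^2=\{0\}$, we get $\mathcal H=H^2\circ u$. So $f=h\circ u$, and $h$ is bounded because $u$ has dense range.

Suppose $h=k\circ v$ with $v$ inner. We may assume $v(0)=0$. Then $v\circ u\in\mathcal V$, so $u=l\circ v\circ u$ for some $l\in H^2$. Hence $l\circ v=\mathrm{id}$, and $v$ is an automorphism by (F2). ∎

The idea of passing from pairs of inner functions to a Riemann surface is due to Stephenson [S].

**Lemma 6.** *If $h_1,h_2$ are primitive, then every two-sided branch of $V(h_1,h_2)$ is the graph of an automorphism. Consequently, if $h_1\circ v_1=h_2\circ v_2$ with $v_1,v_2$ inner, then $v_2=\gamma\circ v_1$ and $h_1=h_2\circ\gamma$ for some $\gamma\in\operatorname{Aut}\mathbb D$.*

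*Proof.* Let $S_0$ be a two-sided branch. Let $\Omega=\mathbb D_1\sqcup\mathbb D_2$ be two copies of the disc, and put $\Phi=h_i$ and $Q=Q_{h_i}$ on $\mathbb D_i$. For $x\in\mathbb D_i$ and $y\in\mathbb D_j$, write $x\sim y$ if $(x,y)\in\Gamma(h_i,h_j)$ and $(y,x)\in\Gamma(h_j,h_i)$. By (5) this is an equivalence relation. By Lemma 2, $x\sim y$ exactly when $(x,y)$ lies on a two-sided branch. Both $\Phi$ and $Q$ are constant on equivalence classes.

Let $\pi:\Omega\to W=\Omega/{\sim}$ be the quotient map. The relation is closed, being a locally finite union of branches. The map $\pi$ is open, because the saturation of an open set $O$ is the union of the open sets $\varphi_S(\alpha_S^{-1}(O))$ over two-sided $S$. So $W$ is Hausdorff and second countable. It is connected because $S_0$ links the two discs.

Near $x\in\Omega$ choose a coordinate disc $U$ in which $\Phi=\Phi(x)+t^n$. In $U\times U$ the relation is a union of lines $t'=\omega t$ with $\omega^n=1$. The numbers $\omega$ that occur form a group, say of order $d$. Then $t^d$ is a chart on $\pi(U)$.

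The function $F$ on $W$ induced by $\Phi$ is holomorphic and nonconstant in each chart. So the transition maps are holomorphic off discrete sets. Being continuous, they are holomorphic everywhere. Thus $W$ is a Riemann surface and $\pi$ is holomorphic. Since $F$ is bounded, $W$ has a universal covering $p:\mathbb D\to W$.

Lift $\pi|_{\mathbb D_i}$ to write it as $p\circ u_i$. We have $Q=\widehat Q\circ\pi$ with $\widehat Q$ continuous and positive on $W$. Hence $Q_{h_i}=\widehat Q\circ p\circ u_i$. The left side has radial limit $0$ almost everywhere, so $u_i$ is inner. Since $h_i=(F\circ p)\circ u_i$ is primitive, $u_i$ is an automorphism.

On $S_0$ we have $p(u_1(z))=p(u_2(w))$. So $S_0$ is covered by the graphs of the countably many automorphisms $u_2^{-1}\circ\delta\circ u_1$, where $\delta$ is a deck transformation of $p$. Being irreducible, it equals one of them. The last assertion follows from Lemma 1(b). ∎

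Lemmas 5 and 6 give existence and uniqueness of the factorization in Theorem B.

Let $h$ be primitive. The group $G_h$ is discrete because the fibres of $h$ are discrete. An elliptic element would have finite order $d\ge2$, and would make $h$ a function of the $d$-th power of an automorphism. So $G_h$ acts freely. The surface $\mathbb D/G_h$ carries a nonconstant holomorphic function and is therefore noncompact. Hence its fundamental group $G_h$ is free. Choosing signs on free generators, we make $\gamma\mapsto U_\gamma$ a unitary representation of $G_h$.

## 5. Proof of Theorem B

**Lemma 7.** *If $XT_f=T_gX$ and $XT_f^*=T_g^*X$, then every branch in $\operatorname{supp}X$ is two-sided.*

*Proof.* We first extend $X$ to $L^2$ by the standard argument for subnormal operators. The finite sums $\sum\bar f^nk_n$ with $k_n\in H^2$ are dense in $L^2$. Indeed, their closure is shift invariant and contains $H^2$, so it is either $L^2$ or $qH^2$ with $|q|=1$. In the second case, invariance under $\bar f$ would give $\bar f\in H^2$, which is false.

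Assume $\|X\|\le1$. The operator $Y=(I-X^*X)^{1/2}$ commutes with $T_f$. From $\|\sum\bar f^nk_n\|^2=\sum_{n,l}\langle f^lk_n,f^nk_l\rangle$ we get
$$\Big\|\sum\bar f^nk_n\Big\|^2=\Big\|\sum\bar g^nXk_n\Big\|^2+\Big\|\sum\bar f^nYk_n\Big\|^2.$$
So $\widetilde X(\sum\bar f^nk_n)=\sum\bar g^nXk_n$ defines a contraction on $L^2$, and $\widetilde XM_f=M_g\widetilde X$. It commutes with $P_+$, because $T_g^{*n}X=XT_f^{*n}$.

Let $Z$ be the transpose of $\widetilde X$ with respect to $[\cdot,\cdot]$. The transpose of $P_+$ is $I-P_+$, so $Z$ commutes with $P_+$. Also $ZM_g=M_fZ$. Thus $X^t=Z|_{H^2}$ belongs to $\mathcal I(f,g)$, and
$$R_X(z,w)=[\widetilde X(fc_w),c_z]=[\widetilde Xc_w,gc_z]=[c_w,Z(gc_z)]=R_{X^t}(w,z).$$
Now apply Proposition 4 to both $X$ and $X^t$. ∎

**Proposition 8.** *Let $h$ be primitive and $G=G_h$. Then $\mathcal M=\{T_h,T_h^*\}'$ equals $\mathcal N=\{U_\gamma:\gamma\in G\}''$. It has a faithful normal tracial state $\tau$ with $\tau(U_\gamma)=0$ for $\gamma\neq\mathrm{id}$. Hence $\mathcal M\cong L(G)$.*

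*Proof.* Clearly $\mathcal N\subset\mathcal M$. After conjugating by some $U_\sigma$, we may assume that $h(0)$ is regular for $h$. By Lemmas 6 and 7, each $X\in\mathcal M$ is supported on graphs of elements of $G$.

*Step 1. For self-adjoint $X\in\mathcal M$, the function $R_X(z,z)/h'(z)$ is a real constant of modulus at most $\|X\|$.*

For a subgroup $G_0\le G$, let $\mathcal C(G_0)$ be the set of self-adjoint $Y\in\mathcal M$ such that

- $\|Y\|\le\|X\|$;
- $R_Y(z,z)=R_X(z,z)$ for all $z$;
- $Y$ is supported on graphs of elements of $G_0$.

These sets are convex and compact in the weak operator topology, and $X\in\mathcal C(G)$. For a chain of subgroups, $\mathcal C(\bigcap G_i)=\bigcap\mathcal C(G_i)$. By compactness and Zorn's lemma there is a minimal subgroup $G_0$ with $\mathcal C(G_0)\neq\emptyset$. We show that $G_0$ is trivial.

The orbit $G_0\cdot0$ lies in a fibre of $h$, so there is a Blaschke product $b$ with simple zeros exactly on this orbit. For $\gamma\in G_0$, the function $b\circ\gamma$ is a Blaschke product with the same zeros. So $b\circ\gamma=\chi(\gamma)b$ for a character $\chi$ of $G_0$.

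Let $Y\in\mathcal C(G_0)$. Lemma 3, applied at the points of the orbit, gives $Y(bH^2)\subset bH^2$. Hence $Y'=T_b^*YT_b$ satisfies $T_bY'=YT_b$. Since $T_b$ is injective, $Y'$ commutes with $T_h$. It is self-adjoint, so it belongs to $\mathcal M$. By (2),
$$b(z)R_{Y'}(z,w)=b(w)R_Y(z,w)\qquad\text{on }V(h,h).$$
Thus $Y'$ has the same support as $Y$, and
$$R_{Y'}(z,\gamma z)=\chi(\gamma)R_Y(z,\gamma z)\qquad(\gamma\in G_0).$$
So $Y\mapsto Y'$ is a continuous affine self-map of $\mathcal C(G_0)$. By the Markov–Kakutani theorem it has a fixed point. The last identity shows that this fixed point lies in $\mathcal C(\ker\chi)$. By minimality, $\chi=1$.

Thus $b$ is $G_0$-invariant. The space $\mathcal H$ of $G_0$-invariant functions in $H^2$ therefore satisfies $\mathcal H=\mathbb C\oplus b\mathcal H$. As in Lemma 5, it follows that $h\in H^\infty\circ b$. Since $h$ is primitive, $b$ has only one zero. Since $G$ acts freely, $G_0$ is trivial.

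We have found $Y\in\mathcal C(\{\mathrm{id}\})$. By (2), $YT_z-T_zY$ has empty support, so it is zero. A self-adjoint operator commuting with $T_z$ is a real scalar $c$. Hence $R_X(z,z)=R_Y(z,z)=c\,h'(z)$ with $|c|\le\|X\|$.

*Step 2. The state.* By Step 1 and linearity,
$$R_X(z,z)=\tau(X)h'(z)\qquad(X\in\mathcal M),$$
where $\tau$ is a state on $\mathcal M$. It is normal, since $\tau(X)=(X\Delta_0h)(0)/h'(0)$.

Directly from the definitions, $R_{U_\gamma X}(z,z)=j_\gamma(z)R_X(\gamma^{-1}z,z)$. This gives $\tau(U_\gamma)=0$ for $\gamma\ne\mathrm{id}$. With Lemma 3 it also gives, for $X\in\mathcal M$,
$$\tau(U_\gamma X)=0\ \text{ for all }\gamma\in G\quad\Longrightarrow\quad X=0.\tag{6}$$
By (6) and the Cauchy–Schwarz inequality, $\tau$ is faithful.

Suppose $h(z)=h(0)$ and $e\in H^2$ vanishes on this fibre except possibly at $z$. Then (3) gives $(Xe)(z)=\tau(X)e(z)$. Take $e=\Delta_0h/h'(0)$. The function $U_\gamma^{-1}e$ vanishes on the fibre except at $\gamma^{-1}(0)$, where it equals $1/j_\gamma(0)$. Therefore
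$$\tau(U_\gamma XU_\gamma^{-1})=j_\gamma(0)\,(XU_\gamma^{-1}e)(\gamma^{-1}(0))=\tau(X).$$
By normality, $\tau(AX)=\tau(XA)$ for all $A\in\mathcal N$ and $X\in\mathcal M$.

*Step 3. $\mathcal M=\mathcal N$.* Let $X\in\mathcal M$ with $0\le X\le I$. For positive $A\in\mathcal N$,
$$0\le\tau(AX)=\tau(A^{1/2}XA^{1/2})\le\tau(A).$$
The Radon–Nikodym theorem for the finite trace $\tau|_{\mathcal N}$ gives $X_0\in\mathcal N$ with $\tau(AX)=\tau(AX_0)$ for all $A\in\mathcal N$. By (6), $X=X_0$.

Finally, the $U_\gamma$ form an orthonormal basis of $L^2(\mathcal N,\tau)$. So the GNS representation identifies $\mathcal N$ with $L(G)$. ∎

*Proof of Theorem B.* By (F4), $T_f\cong T_h\otimes I_{K_u}$. So Proposition 8 gives part 1, and part 2 follows. The "if" direction of part 3 is also (F4).

Conversely, suppose $T_g\cong T_f$. Then $g$ is nonconstant; write $g=h_1\circ v$ with $h_1$ primitive and $v$ inner. Let $(W_{ij})$ be the matrix of a unitary carrying $T_h\otimes I_{K_u}$ to $T_{h_1}\otimes I_{K_v}$. Each entry intertwines $T_h$ with $T_{h_1}$, and $T_h^*$ with $T_{h_1}^*$. Some entry is nonzero. By Lemmas 3, 7 and 6, $h_1=h\circ\gamma$ for an automorphism $\gamma$.

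Replacing $v$ by $\gamma\circ v$, we may assume $h_1=h$. Then $W_{ij}\in\mathcal M$, and
$$\deg u=\sum_j\sum_i\tau(W_{ij}^*W_{ij})=\sum_i\sum_j\tau(W_{ij}W_{ij}^*)=\deg v.\qquad∎$$

**Remark.** Free groups of every rank $0\le r\le\infty$ occur. Let $h$ be the universal covering of the domain $O$ obtained by removing from $\mathbb D$ a locally finite family of $r$ disjoint closed discs. Suppose $h=k\circ v$ with $v$ inner. Then $k(\mathbb D)\subset\operatorname{int}\overline O=O$, so $k=h\circ\psi$ for a self-map $\psi$. Now $\psi\circ v$ is a deck transformation, so $v$ is injective. Thus $h$ is primitive, and $G_h\cong\pi_1(O)$ has rank $r$.

## 6. Proof of Theorem C

*Openness and density.* For each $z$, the map $f\mapsto Q_f(z)^{1/2}$ is a Hilbertian seminorm dominated by $\|f\|_\infty$. So $(*)$ is an open condition.

Given $f$ and $\varepsilon>0$, choose $a$ with $Q_f(a)+\varepsilon^2>\sup Q_f$. Let $b$ be an automorphism vanishing at $a$. Then $Q_b=1-|b|^2$ tends to $0$ at $\mathbb T$, so the left side of $(*)$ is the same for $f$ and $f\pm\varepsilon b$. By the parallelogram law,
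$$Q_{f+\varepsilon b}(a)+Q_{f-\varepsilon b}(a)=2Q_f(a)+2\varepsilon^2>2\sup Q_f.$$
So one of $f\pm\varepsilon b$ satisfies $(*)$.

*The commutant.* Assume $(*)$. Choose $c<\sup Q_f$ such that $K=\{Q_f\ge c\}$ is compact, and let $z_0$ be a maximum point of $Q_f$.

Let $S$ be a full branch of $V(f,f)$. Since $\alpha_S$ has dense range, there are points $(z_n,w_n)\in S$ with $z_n\to z_0$. By Lemma 2, $w_n\in K$ for large $n$. Since $S$ is closed, it contains a point $(z_0,w_0)$. Lemma 2 and maximality give $Q_f(z_0)=Q_f(w_0)$. So $S$ is two-sided, again by Lemma 2.

Write $f=h\circ B$ with $h$ primitive and $B$ inner. Then $Q_f=Q_h\circ B$. Choose a regular value $\lambda$ of $B$ in the nonempty open set $\{Q_h>c\}$. Its fibre lies in $K$ and is therefore finite. So $(B-\lambda)/(1-\bar\lambda B)$ is a finite Blaschke product, and hence so is $B$.

The set $\{Q_h\ge c\}=B(K)$ is compact, nonempty and $G_h$-invariant. Thus $h$ satisfies $(*)$, and the discrete group $G_h$ is finite. Being free, it is trivial.

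For each full branch $S$, apply Lemma 6 to $h\circ(B\circ\alpha_S)=h\circ(B\circ\varphi_S)$. It gives $B\circ\alpha_S=B\circ\varphi_S$. Hence
$$B(z)=B(w)\qquad\text{for all }(z,w)\in\Gamma_f.\tag{7}$$
Also $f(z)=f(w)$ on $\Gamma_B$. By Theorem A(4), $T_B\in\{T_f\}''$ and $T_f\in\{T_B\}''$. So the two commutants are equal. The same argument applied to $h$ gives $\{T_h\}'=\{T_z\}'$.

*Quasisimilarity.* Suppose that $T_f$ and $T_g$ are intertwined in both directions by injective operators with dense range. Then $g$ is nonconstant, and there are full branches $S$ of $V(f,g)$ and $S'$ of $V(g,f)$. The open set $\varphi_S(\mathbb D)$ meets the dense set $\alpha_{S'}(\mathbb D)$. So there are points $(x,y)\in S$ and $(y,x')\in S'$. By (5), $(x,x')\in\Gamma_f$, and therefore
$$Q_f(x)\le Q_g(y)\le Q_f(x')=Q_f(x).$$
Thus $S$ is two-sided. By Lemmas 5 and 6, $g=h\circ v$ with $v$ inner.

In the decompositions (F4), our intertwiners have entries in $\{T_h\}'=\{T_z\}'$. So they also intertwine $T_B$ and $T_v$. Their adjoints give injections between $K_B=\ker T_B^*$ and $K_v=\ker T_v^*$ in both directions. Hence $\deg v=\deg B$, and $T_g\cong T_f$. ∎

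## 7. Proof of Theorem D

Here a Hartogs extension argument replaces Proposition 4. By the closed graph theorem, multiplication $\mathcal A\times\mathcal E\to\mathcal E$ is bounded, and so is each $\Delta_w$ on $\mathcal A$. The identity $\Delta_w-\Delta_{w'}=(w-w')\Delta_w\Delta_{w'}$ shows that $w\mapsto\Delta_w$ is holomorphic. Admissibility gives $B\in\mathcal A$.

For each $z\in\mathbb D$, the function $f-f(z)$ vanishes at the zeros of $B-B(z)$, counting multiplicity. By admissibility, $f-f(z)\in(B-B(z))\mathcal A$. If $X$ commutes with $M_B$, it follows that $X((f-f(z))k)(z)=0$ for all $k\in\mathcal E$. So $X$ commutes with $M_f$.

Conversely, let $X$ commute with $M_f$ and fix $k\in\mathcal E$. Put $L_z(a)=X(ak)(z)$. The map $z\mapsto L_z\in\mathcal A^*$ is holomorphic, and $L_z$ annihilates the ideal $J_z=(f-f(z))\mathcal A$. We must show that $L_z(B-B(z))=0$.

*A resolvent kernel.* Let $Z=\{(z,w)\in\mathbb D\times\overline{\mathbb D}:f(z)=f(w)\}$. For $(z,w)\in(\mathbb D\times\mathbb C)\setminus Z$ there are $p,q\in\mathcal A$ with
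$$p\,(w-\zeta)+q\,(f-f(z))=1.$$
To see this, solve the equation in $A(\mathbb D)$, approximate $p$ and $q$ by polynomials, and divide by the resulting zero-free left side.

The element $p$ is unique modulo $J_z$, so $C(z,w)=L_z(p)$ is well defined. It is holomorphic off $Z$, because at nearby points $(z',w')$ we may replace $p$ by
$$p\cdot\big(p(w'-\zeta)+q(f-f(z'))\big)^{-1}.$$
For $|w|>1$ we have $C(z,w)=L_z((w-\zeta)^{-1})$. For $|w|<1$ we have
$$C(z,w)=\frac{R(z,w)}{f(w)-f(z)},\qquad R(z,w)=L_z(\Delta_wf),\tag{8}$$
and $R$ is holomorphic on $\mathbb D^2$.

*Extension across $\mathbb D\times\mathbb T$.* Let $(z_0,w_0)\in Z$ with $|w_0|=1$. Choose a small disc $D_1$ about $z_0$ such that $f\ne f(z_0)$ on $\partial D_1$. Then choose a disc $D_2$ about $w_0$ such that $Z$ misses $\partial D_1\times\overline{D_2}$.

The moments $\int_{\partial D_1}s^nC(s,w)\,ds$, $n\ge0$, are holomorphic in $w\in D_2$. They vanish for $|w|>1$, so they vanish identically. Hence the function
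$$\widetilde C(z,w)=\frac1{2\pi i}\int_{\partial D_1}\frac{C(s,w)}{s-z}\,ds,$$
which is holomorphic on $D_1\times D_2$, has boundary values $C(\cdot,w)$ on $\partial D_1$. For fixed $w$, the function $C(\cdot,w)$ is holomorphic on $\overline{D_1}$ outside a finite subset of $D_1$. So $\widetilde C=C$ off $Z$. Thus $C$ extends holomorphically to a neighbourhood of $\mathbb D\times\mathbb T$.

*The poles lie on full branches.* By (8), $R$ vanishes on $V(f,f)$ in a neighbourhood of $\mathbb D\times\mathbb T$. So a branch on which $R\not\equiv0$ has no limit point in $\mathbb D\times\mathbb T$. By Lemma 1(a), such a branch is full. By (7),
$$(B(w)-B(z))R(z,w)=0\qquad\text{on }V(f,f).$$

Now suppose $f(z)$ is not a critical value of $f$. The poles of $C(z,\cdot)$ in $\mathbb D$ are then simple, and they are cancelled by $B(w)-B(z)$. So $(B(w)-B(z))C(z,w)$ is holomorphic in $w$ near $\overline{\mathbb D}$. For $\rho>1$ close to $1$, the holomorphic functional calculus in $\mathcal A$ gives
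$$L_z(B-B(z))=\frac1{2\pi i}\int_{|w|=\rho}(B(w)-B(z))\,C(z,w)\,dw=0.$$
This holds for all but countably many $z$, and so for all $z$. Hence $X$ commutes with $M_B$.

*The Hölder algebra.* The map $(k_0,\dots,k_{n-1})\mapsto\sum_j\zeta^j(k_j\circ B)$ is a bounded bijection $\Lambda_\beta^n\to\Lambda_\beta$. Indeed, given $k\in\Lambda_\beta$, the numbers $k_j(\lambda)$ must be the coefficients of the polynomial of degree less than $n$ that interpolates $k$ on $B^{-1}(\lambda)$, counting multiplicity. These coefficients are holomorphic in $\mathbb D$ by Hermite's formula. They are $\beta$-Hölder up to $\mathbb T$ because $B$ has no critical points on $\mathbb T$.

This isomorphism carries multiplication by the variable on $\Lambda_\beta^n$ to $M_B$. Suppose $Y$ commutes with the former. Since $\Lambda_\beta$ is stable under $\Delta_\lambda$, the value $(YF)(\lambda)$ depends only on $F(\lambda)$. So $Y$ is multiplication by a matrix $A$, whose columns are the images of the constant basis vectors. Thus the commutant is $M_n(\Lambda_\beta)$.

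The inverse of an invertible commuting operator also commutes. An element of $M_n(\Lambda_\beta)$ is invertible exactly when its determinant has no zeros on $\overline{\mathbb D}$. This gives the spectral formula. ∎

## 8. A Hölder symbol outside the Cowen–Thomson class

The next example shows that Theorems C and D cannot be obtained by verifying (CT). Its proof uses the classical device of steering the partial sums of a lacunary series.

**Proposition 9.** *Let $a=3/4$ and let $q$ be a sufficiently large integer. The function*
$$f(z)=\sum_{j\ge0}a^jz^{q^j}$$
*belongs to $\Lambda_\beta$ with $\beta=\log(4/3)/\log q$, and takes every value in $f(\mathbb D)$ infinitely often. So $f$ violates (CT). Nevertheless $\{T_f\}'=\{T_z\}'$.*

*Proof.* The Hölder estimate is the standard one for Weierstrass series. Put $S_k=\sum_{j<k}a^jz^{q^j}$, with $S_0=0$. Then $|S_k'|\le(aq)^k/(aq-1)$ on $\overline{\mathbb D}$.

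Fix $\lambda\in f(\mathbb D)$. By Hurwitz's theorem there is a least $N\ge0$ with $\lambda\in S_{N+1}(\mathbb D)$. Then $|\lambda-S_N(\zeta_N)|\le a^N$ for some $\zeta_N\in\mathbb T$. This is clear for $N=0$. For $N\ge1$ it holds because $\lambda$ lies outside $S_N(\mathbb D)$ but within distance $a^N$ of it.

We choose points $\zeta_k\in\mathbb T$, $k>N$, inductively. Put $y_k=a^{-k}(\lambda-S_k(\zeta_k))$. Moving $\zeta_k$ along an arc of length at most $\pi q^{-k}$, we reach a point $\zeta_{k+1}$ whose $q^k$-th power is any prescribed $e^{i\theta}$. Then
$$y_{k+1}=a^{-1}(y_k-e^{i\theta})+O(1/q),$$
with an absolute implied constant.

Since $|y_N|\le1$, we can first make $|y_N-e^{i\theta}|=1$. This gives $|y_{N+1}|=4/3+O(1/q)$. Whenever $1/2\le|y_k|\le3/2$, we can make $|y_k-e^{i\theta}|=1/2$. So we obtain $|y_k|=2/3+O(1/q)$ for all $k\ge N+2$.

Put $z=\zeta_k\exp(-s/q^k)$, with $s$ in a fixed compact subset of the right half-plane. As $q\to\infty$,
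$$a^{-k}(f(z)-\lambda)=\zeta_k^{q^k}e^{-s}-y_k+o(1),$$
uniformly in $s$, $k$ and $\lambda$. The main term has a zero $s_k$ with $|\operatorname{Im}s_k|\le\pi$ and $\operatorname{Re}s_k=\log(3/2)+O(1/q)$. For large $q$, Rouché's theorem on the circle $|s-s_k|=1/5$ gives a zero $z_k\in\mathbb D$ of $f-\lambda$ for every $k\ge N+2$. Since $|z_k|\to1$, there are infinitely many zeros.

Finally, $f$ takes the value $4$ on $\mathbb T$ only at $1$. So the Blaschke product in Theorem C has degree one. ∎
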